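\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mathe}{Main theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\uc}{\mathbb S^1}
\newcommand{\M}{\mathcal M}
\newcommand{\si}{\sigma}
\newcommand{\ta}{\theta}
\newcommand{\mg}{\mathbf g}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Harmonic measure rigidity]{Harmonic Measure Rigidity of Laminations, Julia Sets and the Mandelbrot Set}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Invariant laminations with unrelated dynamics are often carried to one another by homeomorphisms of the circle. We prove a rigidity theorem of Mostow type for such maps. Given two non-elementary invariant laminations of any degrees, either they are related by an invariant affine correspondence, or every local homeomorphism between them sends a set of full measure to a set of Hausdorff dimension at most $1-\varepsilon$.

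Thus the lamination of a locally connected Julia set, other than a Jordan curve or a segment, is determined up to such a correspondence by the plane topology and the harmonic null sets of any open piece. Among quadratic laminations it is determined up to reflection. We also show that every plane homeomorphism between pieces of the Mandelbrot set is singular for harmonic measure, except where it agrees with the identity or with complex conjugation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries}
For a polynomial $P$ of degree at least two, let $K_P$ be its filled Julia set and $J_P$ its Julia set. Let $\M$ be the Mandelbrot set. The conformal shape of a small piece of $J_P$ nearly determines $P$. Theorem~\ref{t:dfg}, due to Dujardin, Favre and Gauthier, is one form of this principle.

\begin{thm}[{\cite[Theorem B]{dfg}}]\label{t:dfg}
Let $P,Q$ be polynomials. Suppose that $P$ satisfies the topological Collet--Eckmann condition and that $J_P$ is not a circle or a segment. Let $\varphi$ be holomorphic on a domain $U$ meeting $J_P$, with $\varphi^{-1}(J_Q)=J_P\cap U$. Then the graph of $\varphi$ lies in an irreducible algebraic curve which is preperiodic under $(P^a,Q^b)$ for some $a,b\ge1$.
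\end{thm}

This continues work of Levin \cite{lev} and Luo \cite{luo}. Luo also proved that $\partial\M$ has no non-trivial local conformal symmetries. Ji and Xie \cite[Question 1.1]{jx} pose and study the problem of classifying holomorphic, real analytic and $C^1$ local homeomorphisms between Julia sets, or between measures of maximal entropy. They point out that continuous maps cannot be rigid in the same sense, because of stable deformations. In fact the topology of a Julia set does not even detect the degree: by \cite{lmm}, the Julia set of $z^2-3/4$ is quasiconformally equivalent to the ``fat Basilica'' Julia set of any polynomial. The Mandelbrot set is flexible too, since surgery yields many homeomorphisms between its pieces \cite{bf,jung}.

What survives a stable deformation is the \emph{invariant lamination} of Thurston \cite{thu}. If $J_P$ is connected and locally connected, then each external ray lands, and the lamination $\sim_P$ identifies two angles when their rays land together. It determines the dynamics of $P$ on $J_P$ up to conjugacy. Laminations are very diverse. For instance, Thurston showed that quadratic laminations have no wandering gaps, while Blokh, Curry and Oversteegen \cite{bco} found, near every cubic critical portrait, uncountably many polynomials with wandering gaps and with pairwise non-conjugate dynamics. These examples are told apart by their dynamics. It is natural to ask how much of the lamination is visible in the Julia set when both the dynamics and the conformal structure are forgotten.

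We show that essentially all of it is visible, provided that one remembers which sets have zero harmonic measure. (For a polynomial, harmonic measure is the measure of maximal entropy.) No regularity beyond continuity is imposed on the maps, and no condition is imposed on the critical orbits.

The model for our statement is Mostow's dichotomy for boundary maps of Fuchsian groups \cite{mos}, in the form involving Hausdorff dimension due to Bishop and Steger \cite{bs}. Unlike those boundary maps, our homeomorphisms are not assumed to be equivariant. Several ideas in the proofs are borrowed. Magnifying a map until it becomes affine goes back to \cite{mos}. Playing a finiteness statement against a periodic point is the method of \cite{lev,luo,dfg}, and Luo \cite{luo} used laminations to study conformal symmetries. The count of inverse branches in Theorem~\ref{t:affine} is modeled on \cite{flm}. Lemma~\ref{l:sim} is a combinatorial version of the similarity between $\M$ and Julia sets at typical parameters \cite{gs}.

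\subsection{Statement of the results}
Let $\uc=\R/\Z$ and $\si_d(t)=dt$. A \emph{hole} of a finite set $\mg\subset\uc$ with at least two points is a component $(a,b)$ of $\uc\sm\mg$, oriented counterclockwise. An \emph{invariant lamination of degree $d\ge2$} is an equivalence relation $\sim$ on $\uc$ such that:
\begin{enumerate}
\item its graph is closed and its classes are finite;
\item distinct classes have disjoint convex hulls in the closed disk;
\item $\si_d$ maps each class onto a class;
\item if $(a,b)$ is a hole of a class $\mg$ and $\si_d(\mg)$ is not a point, then $(\si_d(a),\si_d(b))$ is a hole of $\si_d(\mg)$.
\end{enumerate}
The relations $\sim_P$ have these properties; for the finiteness of classes see \cite{bl,kiwi}. A class with at least three points is a \emph{gap}. It is \emph{wandering} if it is not preperiodic and all iterates of $\si_d$ are injective on it.

A \emph{pair} consists of two distinct equivalent points. By (2), two pairs whose chords cross lie in one class. We call $\sim$ \emph{non-elementary} if every open arc contains a pair. For $\sim_P$ this excludes only the cases when $J_P$ is a Jordan curve or a segment (Lemma~\ref{l:nonel}). We freely lift laminations to $\R$ and regard arcs as intervals. The length of an interval $I$ is denoted by $|I|$.

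\subsubsection{Isomorphisms and commensurability}
Let $\sim$ and $\approx$ be invariant laminations of degrees $d$ and $e$.

\begin{defn}
An \textbf{isomorphism} from $\sim$ to $\approx$ is a homeomorphism $H:I\to I'$ between open arcs such that, for $x,y\in I$, we have $x\sim y$ if and only if $H(x)\approx H(y)$.
\end{defn}

Isomorphisms are local, may reverse orientation, and need not respect the dynamics.

\begin{defn}\label{d:comm}
The laminations are \textbf{commensurable} if there are a common power $D=d^p=e^q>1$, coprime integers $r>0$ and $s\ne0$, an angle $\rho$ fixed by $\si_D$, and a finite set $F\subset\uc$ such that
\[
rt\sim rt'\iff st+\rho\approx st'+\rho
\]
whenever $t$ and $t'$ lie in the same component of $\uc\sm F$.
\end{defn}

The closed curve $\{(rt,st+\rho)\}$ in the torus is invariant under $(\si_d^p,\si_e^q)$. It plays the part of the algebraic curve in Theorem~\ref{t:dfg}.

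\begin{mathe}
For non-elementary invariant laminations $\sim$ and $\approx$, exactly one of the following holds:
\begin{enumerate}
\item they are commensurable;
\item there is $\varepsilon>0$ such that every isomorphism $H:I\to I'$ from $\sim$ to $\approx$ maps some subset of $I$ of full Lebesgue measure onto a set of Hausdorff dimension at most $1-\varepsilon$.
\end{enumerate}
If both have degree two, then {\rm(1)} holds if and only if they are equal or differ by the reflection $t\mapsto-t$.
\end{mathe}

In particular, (2) holds whenever $\log d/\log e$ is irrational.

\subsubsection{Homeomorphisms of the plane}
Let $K,K'$ be non-degenerate full plane continua, with harmonic measures $\omega_K,\omega_{K'}$ seen from infinity. A \emph{partial homeomorphism} from $K$ to $K'$ is a homeomorphism $h:U\to U'$ between open subsets of the plane with $h(K\cap U)=K'\cap U'$. It is \emph{singular on} a Borel set $Z\subset U$ if $h_*(\omega_K|_Z)$ and $\omega_{K'}$ are mutually singular. It is \emph{singular} if it is singular on $U$.

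\begin{thm}\label{t:julia}
Let $J_P$ and $J_Q$ be connected and locally connected, and neither Jordan curves nor segments. There is a partial homeomorphism from $K_P$ to $K_Q$ which is not singular if and only if $\sim_P$ and $\sim_Q$ are commensurable.

Suppose that such a map exists, that $J_P$ and $J_Q$ are dendrites, and that $P$ satisfies the topological Collet--Eckmann condition. Then some irreducible algebraic curve, neither horizontal nor vertical, is preperiodic under $(P^a,Q^b)$ or $(P^a,\ol Q{}^b)$ with $a,b\ge1$. Here $\ol Q$ is obtained by conjugating the coefficients of $Q$.
\end{thm}

The two exceptions are necessary, since the circle and the segment are Julia sets in every degree. By Theorem~\ref{t:wander}, commensurability classes are countable, and the sizes of wandering gaps are constant on them. Hence the presence of wandering gaps can be read from the topology and the null sets of any piece of a Julia set. Moreover, each of the uncountable families in \cite{bco} has an uncountable subfamily whose distinct members admit only singular partial homeomorphisms to one another.

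\begin{thm}\label{t:mand}
Every partial homeomorphism $h:U\to U'$ from $\M$ to $\M$ is singular on the set $\{c\in U: h(c)\ne c,\ h(c)\ne\ol c\}$. In particular, if $h_*(\omega_\M|_U)$ is absolutely continuous with respect to $\omega_\M$, then $h(c)\in\{c,\ol c\}$ for all $c\in U\cap\partial\M$.
\end{thm}

Theorem~\ref{t:mand} does not assume that $\M$ is locally connected. We do not treat homeomorphisms which fail to extend to the plane, and our proof gives no explicit value of $\varepsilon$.

\section{Combinatorial Rigidity}

In this section we classify the laminations which admit an affine isomorphism.

\subsection{Pulling back pairs}

The first lemma supplies a finite set of angles which replaces the set of critical values.

\begin{lem}\label{l:lift}
For an invariant lamination $\sim$ of degree $d$ there is a non-empty finite set $V\subset\uc$ with the following property. If $I\subset\R$ is an interval and $\si_d^j(I)\cap V=\emptyset$ for $1\le j\le n$, then for $x,y\in I$ we have $x\sim y$ if and only if $\si_d^n(x)\sim\si_d^n(y)$.
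\end{lem}

\begin{proof}
Call a hole $(a,b)$ of a class \emph{split} if some component $(a',b')$ of its preimage has $a'\not\sim b'$. The class of $a'$ maps onto the class of $a$. By property (4), it has a hole $(a',b'')$ with $\si_d(b'')=b$. Since $b''\ne b'$, the chord $a'b''$ joins two different components of $\si_d^{-1}[a,b]$.

Suppose that $k$ split holes have disjoint closures. The corresponding $k$ chords are edges of convex hulls of classes, so they do not cross. Their endpoints lie in $2k$ disjoint closed arcs. Moving each $b''$ to the other endpoint of its arc, we obtain $k$ disjoint chords, each joining two points with the same $\si_d$-image. These chords cut the disk into $k+1$ parts, and each part meets the circle in a set whose length is a positive multiple of $1/d$. Hence $k\le d-1$.

The closures of split holes which miss the angle $0$ are thus compact subintervals of $(0,1)$, no $d$ of which are pairwise disjoint. Some set of at most $d-1$ points meets them all. Indeed, for a finite family one repeatedly takes the leftmost right endpoint of the intervals not yet met, and the general case follows by compactness. Let $V$ consist of these points and $0$.

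It suffices to treat $n=1$. If $x<y$ in $I$ and $\si_d(x)\sim\si_d(y)$, then $\si_d[x,y]$ is a finite union of closures of holes of one class. None of them is split, because the union misses $V$. Hence $x\sim y$. The converse is property (3).
\end{proof}

\begin{lem}\label{l:hole}
Let $H:I\to I'$ be an isomorphism from $\sim$ to $\approx$, with $\sim$ non-elementary of degree $d$. Then $I$ contains the closure of a hole $G$ of a $\sim$-class. The arc $H(G)$ is a hole of a $\approx$-class, and $H$ maps the classes in $G$ onto the classes in $H(G)$. For all large $n$, every $\sim$-class is the $\si_d^n$-image of a class in $G$.
\end{lem}

\begin{proof}
The arc $I$ contains a pair, so it contains two consecutive points of a class together with the hole $G$ between them. The endpoints of $H(G)$ are equivalent to each other and to no point of $H(G)$, so $H(G)$ is a hole. A class which meets a hole lies in that hole; this gives the claim about $H$. Finally, $\si_d^n(G)=\uc$ for large $n$.
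\end{proof}

In particular, two non-elementary laminations of the same degree which agree on an open arc are equal.

\subsection{Main rigidity lemma}

In this subsection $\sim$ and $\approx$ are non-elementary of degrees $d$ and $e$. Let $V$ and $V'$ be their sets from Lemma~\ref{l:lift}.

\begin{lem}\label{l:finite}
Let $W$ be an open interval and $\lambda>1$. Up to adding integers, only finitely many affine maps with slope of modulus in $[1/\lambda,\lambda]$ send $\sim$-equivalent points of $W$ to $\approx$-equivalent points.
\end{lem}

\begin{proof}
Otherwise there are such maps $A_k$ converging to an affine map $A$, with $A_k\ne A$. Since $\approx$ is closed, $A$ has the same property. Choose two disjoint closed subintervals of $W$, shorter than $1/(2\lambda)$, each bounded by a pair. The affine function $A_k-A$ has a zero on at most one of them. After passing to a subsequence, it has no zero on a fixed one, say $[a,b]$.

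For large $k$ the points $A_k(a),A_k(b)$ are then obtained by moving $A(a),A(b)$ slightly in the same direction. The two chords cross, so $A_k(a)\approx A(a)$. As $A_k(a)\ne A(a)$ and $A_k(a)\to A(a)$, the class of $A(a)$ is infinite, a contradiction.
\end{proof}

\begin{lem}\label{l:rational}
If there is an affine isomorphism $A:W\to W'$ from $\sim$ to $\approx$, then $d$ and $e$ have a common power greater than $1$, and $A$ has rational coefficients.
\end{lem}

\begin{proof}
Take a $\si_d$-periodic point $x_0\in W$, of period $n$, whose cycle misses $V$. There are infinitely many such points. Put $\tau(x)=x_0+d^{-n}(x-x_0)$. By Lemma~\ref{l:lift}, $\tau$ sends pairs to pairs on a small interval $W_0\subset W$ centered at $x_0$.

Choose integers $p_k$ with $d^{nk}\le e^{p_k}<e\,d^{nk}$, and let
\[
A_k(x)=e^{p_k}A(\tau^k(x)).
\]
These maps send equivalent points of $W_0$ to equivalent points, and their slopes are bounded away from $0$ and $\infty$. By Lemma~\ref{l:finite}, $A_l-A_k$ is an integer constant for some $k<l$. Comparing slopes gives $e^{p_l-p_k}=d^{n(l-k)}$. Evaluating at $x_0$ gives $(e^{p_l}-e^{p_k})A(x_0)\in\Z$. Thus $A$ takes rational values at infinitely many rational points.
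\end{proof}

\begin{thm}\label{t:affine}
The laminations $\sim$ and $\approx$ are commensurable if and only if there is an affine isomorphism from $\sim$ to $\approx$.
\end{thm}

\begin{proof}
If they are commensurable, then $rt\mapsto st+\rho$, for $t$ in a short interval missing $F$, is an affine isomorphism.

Conversely, let $A:W\to W'$ be an affine isomorphism. By Lemma~\ref{l:rational} we may write $A(rt)=st+b$, with $r>0$ and $s$ coprime and $b$ rational. Put $T_0=\{t\in\R:rt\in W\}$. Choose a common power $D=d^p=e^q>1$. Replacing it by a power, we may assume that $D^2b\equiv Db\pmod1$. Let $\rho=Db$. Then for $N\ge1$,
\begin{equation}\label{e:push}
\si_d^{pN}(rt)=rD^Nt,\qquad \si_e^{qN}(st+b)=sD^Nt+\rho .
\end{equation}
Fix $l\ge1$ so large that
\[
2r\,\#V\,d^{-l}+2|s|\,\#V'\,e^{-l}<|T_0|/2 .
\]
Let $F$ be the finite set of $t\in\uc$ such that $rt\in\si_d^j(V)$ or $st+\rho\in\si_e^j(V')$ for some $0\le j<l$.

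Let $J$ be a closed arc in $\uc\sm F$. For large $N$ consider its $D^N$ disjoint preimages $J_i=(J+i)/D^N$. Discard $J_i$ if $\si_d^j(rJ_i)$ meets $V$ for some $1\le j\le pN$. This cannot happen for $j>pN-l$, by \eqref{e:push} and the choice of $F$. For each $j\le pN-l$, the equation $d^jrt\in V$ has $rd^j\#V$ solutions in $\uc$. Hence at most $2r\,\#V\,d^{-l}D^N$ arcs are discarded. Likewise, discard $J_i$ if $\si_e^j(sJ_i+b)$ meets $V'$ for some $1\le j\le qN$. Altogether fewer than $|T_0|D^N/2$ arcs are discarded.

At least $|T_0|D^N-2$ of the arcs lie in $T_0$, so one of these remains. Let $t,t'\in J$, and let $u,u'$ be their preimages in the remaining arc. By Lemma~\ref{l:lift} and \eqref{e:push},
\[
rt\sim rt'\iff ru\sim ru'\iff su+b\approx su'+b\iff st+\rho\approx st'+\rho. \qedhere
\]
\end{proof}

\subsection{Commensurability classes}

\begin{thm}\label{t:wander}
A non-elementary invariant lamination is commensurable with only countably many others. If it has a wandering gap with $k$ points, then so does each of them.
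\end{thm}

\begin{proof}
If $\approx$ is commensurable with $\sim$, then there is an affine isomorphism with rational coefficients on an interval with rational endpoints. These data and $\sim$ determine $\approx$ on an arc. Together with the degree they determine $\approx$, by Lemma~\ref{l:hole}. This proves the first claim.

For a class $\mg$, let $\nu(\mg)$ be the number of cosets of $\Q/\Z$ which meet $\mg$. This number is preserved by $\si_d$ and by affine maps with rational coefficients and non-zero slope. By Lemma~\ref{l:hole}, every value of $\nu$ for $\sim$ is also a value for $\approx$. It remains to show that, for $k\ge3$, a wandering gap with $k$ points exists if and only if some class has $\nu=k$.

Suppose that $a\sim b$, that $a$ is irrational and that $b-a$ is rational. We claim that $\si_d^n(a)=\si_d^n(b)$ for some $n$. Otherwise $\si_d^n(b)-\si_d^n(a)$ takes some non-zero value infinitely often, which gives infinitely many distinct pairs that are rotations of each other. A convergent sequence of them crosses its limit pair, contradicting the finiteness of classes.

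A class is preperiodic if and only if it contains a rational angle, and then all its angles are rational. So if $\nu(\mg)=k\ge3$, then $\mg$ is not preperiodic, and by the claim its images eventually have exactly $k$ points. Conversely, by the claim a wandering gap with $k$ points has $\nu=k$.
\end{proof}

\begin{thm}\label{t:quad}
Two commensurable non-elementary invariant laminations of degree two are equal or differ by the reflection $t\mapsto-t$.
\end{thm}

\begin{proof}
Call an invertible affine map of $\R$ a \emph{link} from $\sim$ to $\approx$ if it preserves equivalence, in both directions, on each component of the complement of some closed discrete subset of $\R$. Compositions and inverses of links are links. Integer translations are links from a lamination to itself, and so is $x\mapsto2x$, by Lemma~\ref{l:lift}. We need two observations.

(i) \emph{If $B(x)=\pm x+b$ is a link and $b$ is rational with odd denominator, then $B$ maps all $\sim$-classes onto $\approx$-classes.} Indeed, $B$ commutes with $\si_2^n$ on $\uc$ for arbitrarily large $n$, so this follows from Lemma~\ref{l:hole}.

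(ii) \emph{No rotation of odd order $n\ge3$ preserves $\sim$, or $\approx$.} The preimage of a class is either one class or two classes interchanged by the half-turn. So the half-turn preserves the lamination, and if (ii) fails, so does the rotation by $1/(2n)\le1/6$. By doubling a pair repeatedly we obtain a pair whose points are at distance greater than $1/4$. It crosses its rotated copy, so its class $\mg$ is invariant under this rotation. Then $\si_2(\mg)$ is invariant under the rotation by $1/n$. Both convex hulls contain the center of the disk, so $\si_2(\mg)=\mg$. This is impossible, since $\mg$ is finite and $\si_2$ is two-to-one on it.

By hypothesis $A(x)=sx/r+\rho$ is a link from $\sim$ to $\approx$, and $\rho$ has odd denominator. Conjugating the translation by $1$, we see that the translation by $s/r$ is a link from $\approx$ to itself. So is the translation by $s/r_0$, where $r_0$ is the odd part of $r$. By (i) and (ii), $r_0=1$. By symmetry $|s|$ is also a power of $2$.

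Precomposing $A$ with a power of $x\mapsto2x$ shows that $\pm x+\rho$ is a link, for one choice of sign. By (i), the $\approx$-classes are the sets $\pm\mg+\rho$, where $\mg$ runs over the $\sim$-classes. Applying $\si_2$ shows that they are also the sets $\pm\mg+2\rho$. Hence the rotation by $\rho$ preserves $\approx$, and $\rho=0$ by (ii).
\end{proof}

\section{Dimension and Harmonic Measure}

\subsection{The drop of dimension}

We will show that, without commensurability, an isomorphism is a definite distance away from being affine on a definite proportion of scales. First we estimate the number of scales on which Lemma~\ref{l:lift} cannot be used.

Let $\sim$ have degree $d$, and fix $m\ge1$. An integer $N>m$ is \emph{$m$-bad} for $x$ if
\[
\dist(\si_d^j(x),V)\le d^{j-N}\quad\text{for some }1\le j\le N-m .
\]
If $N$ is not $m$-bad for $x$, then Lemma~\ref{l:lift} applies to $[x-d^{-N},x+d^{-N}]$ with $n=N-m$. The intervals $[id^{-N},(i+1)d^{-N}]$, $i\in\Z$, are called \emph{$d$-adic of generation $N$}.

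\begin{lem}\label{l:bad}
Let $0<\eta<1$. For all large $m$, the set of points whose $m$-bad integers have upper density greater than $\eta$ has Hausdorff dimension at most $1-\eta/3$.
\end{lem}

\begin{proof}
We ignore the countably many points with two expansions in base $d$. If $N$ is bad for $x$ because of $j$, then there are at most $4\#V$ possibilities for the digits of $x$ in the places $j+1,\dots,N$. This block of places has length at least $m$ and contains $N$.

Suppose that more than $\eta T$ of the integers up to $T$ are bad. Their blocks cover more than $\eta T$ places. A finite family of intervals has a disjoint subfamily covering at least half of its union. So we find at most $T/m$ disjoint blocks of total length at least $\eta T/2$. Such a family is determined by its sets of left and right endpoints. Hence $x$ lies in one of at most
\[
\Big(\sum_{i\le T/m}\binom Ti\Big)^2\,(4\#V)^{T/m}\,d^{T-\eta T/2}
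\]
$d$-adic intervals of generation $T$. If $m$ is large, this is at most $d^{(1-\eta/3)T}$ for all large $T$. Every point of our set is covered in this way for infinitely many $T$, and the lemma follows.
\end{proof}

Let $H$ be an isomorphism from $\sim$ to $\approx$. For $x$ not $d$-adic rational, let $J_N(x)$ be the $d$-adic interval of generation $N$ containing $x$. When it lies in the domain of $H$, define the integer $N^*=N^*(x)$ by
\[
e^{-N^*-1}<|H(J_N(x))|\le e^{-N^*} ,
\]
where $e$ is, as before, the degree of $\approx$. Call a $d$-adic interval $J$ in the domain of $H$ \emph{$k$-even} if each of its $d^k$ equal parts $J'$ satisfies
\[
\Big|\,d^k\,\frac{|H(J')|}{|H(J)|}-1\Big|\le\frac1k .
\]

\begin{lem}\label{l:even}
Let $\sim$ and $\approx$ be non-elementary and not commensurable, and fix $m$. For all large $k$, the following holds for every isomorphism $H$. If $N,N^*>m$ and $J_N(x)$ is $k$-even, then either $N$ is $m$-bad for $x$ with respect to $\sim$, or $N^*$ is $m$-bad for $H(x)$ with respect to $\approx$.
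\end{lem}

\begin{proof}
Suppose that there are counterexamples for a sequence $k\to\infty$. For each of them put
\[
A_k=\si_e^{N^*-m}\circ H\circ\big(\si_d^{N-m}|_{J_N(x)}\big)^{-1}.
\]
This is a homeomorphism from a $d$-adic interval $W$ of generation $m$ onto an arc of length between $e^{-m-1}$ and $e^{-m}$. By Lemma~\ref{l:lift}, it preserves equivalence in both directions. Since it is monotone and $J_N(x)$ is $k$-even, its uniform distance from an affine map is at most $1/k+2d^{-k}$.

Along a subsequence, $W$ is fixed and $A_k$ converges uniformly to a non-constant affine map $A$. The inverse maps converge on the interior of $A(W)$. Both relations are closed, so $A$ is an isomorphism on the interior of $W$. This contradicts Theorem~\ref{t:affine}.
\end{proof}

We are ready to prove the main result, which we restate.

\begin{mathe}
For non-elementary invariant laminations $\sim$ and $\approx$, exactly one of the following holds:
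\begin{enumerate}
\item they are commensurable;
\item there is $\varepsilon>0$ such that every isomorphism $H:I\to I'$ from $\sim$ to $\approx$ maps some subset of $I$ of full Lebesgue measure onto a set of Hausdorff dimension at most $1-\varepsilon$.
\end{enumerate}
If both have degree two, then {\rm(1)} holds if and only if they are equal or differ by the reflection $t\mapsto-t$.
\end{mathe}

\begin{proof}
The last claim follows from Theorem~\ref{t:quad}. An affine isomorphism violates (2), so the two cases exclude each other. Suppose that the laminations are not commensurable.

Let $L=\log d/\log e$. Choose an integer $i_0$ with $d^{i_0}\ge2e$, and put $\eta=1/(6+12i_0L)$. Take $m$ for which Lemma~\ref{l:bad} holds for both laminations, and let $B,B'$ be the two exceptional sets from that lemma. Take $k\ge i_0$ from Lemma~\ref{l:even}. None of these choices depends on $H$.

Fix $H$. It suffices to work in one $d$-adic interval contained in $I$, of generation $N_0$. Call a generation $N\ge N_0$ \emph{even} for $x$ if $J_N(x)$ is $k$-even, and \emph{uneven} otherwise.

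First we count the even generations. Suppose that $x\notin B$ and $H(x)\notin B'$. We claim that for every large $T$,
\begin{equation}\label{e:alt}
\begin{gathered}
|H(J_T(x))|\le d^{-2T},\quad\text{or}\\
\text{at least $T/2$ generations $N\le T$ are uneven for $x$.}
\end{gathered}
\end{equation}
The integer $N^*$ is non-decreasing in $N$ and tends to infinity. If $N$ is even, then
\[
|H(J_{N+i_0}(x))|\le2d^{-i_0}|H(J_N(x))|\le e^{-1}|H(J_N(x))|,
\]
so $(N+i_0)^*>N^*$. Thus each value of $N^*$ comes from at most $i_0$ even generations. If the first alternative in \eqref{e:alt} fails, then $N^*\le2LT$ for all $N\le T$. For large $T$, at most $2\eta T$ integers up to $T$ are bad for $x$, and at most $4\eta LT$ integers up to $2LT$ are bad for $H(x)$. By Lemma~\ref{l:even}, the number of even generations up to $T$ is at most
\[
O(1)+2\eta T+4i_0\eta LT=T/3+O(1).
\]
This proves \eqref{e:alt}.

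Next we show that uneven generations shrink typical intervals. Put $X_N(x)=d^N|H(J_N(x))|$. On an interval $J$ of generation $N$, the ratio $X_{N+k}/X_N$ takes values $q_1,\dots,q_{d^k}$ on the $d^k$ equal parts, and their mean is $1$. Hence the mean of its square root over $J$ is
\[
d^{-k}\sum_i\sqrt{q_i}=1-\tfrac12d^{-k}\sum_i(\sqrt{q_i}-1)^2 .
\]
This is at most $1$. If $J$ is not $k$-even, it is at most $1-\kappa$, where $\kappa\in(0,1)$ depends only on $d$ and $k$.

Let $u_N(x)$ be the number of uneven generations less than $N$ and congruent to $N$ modulo $k$. Along each residue class modulo $k$, the functions
\[
(1-\kappa)^{-u_N}\sqrt{X_N}
\]
form a non-negative supermartingale for normalized Lebesgue measure. They are therefore almost everywhere bounded. That is, for almost every $x$ there is $C(x)$ with $X_N(x)\le C(x)(1-\kappa)^{2u_N(x)}$ for all $N\ge N_0$.

If the second alternative in \eqref{e:alt} holds, then $u_N(x)\ge T/(2k)$ for some $N\in(T,T+k]$. Choose $\gamma\in(0,1)$ with $d^{-\gamma}>(1-\kappa)^{1/k}$. The set $B$ has measure zero. We conclude that for almost every $x$, either $H(x)\in B'$, or
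\[
|H(J_N(x))|\le d^{-(1+\gamma)N}\quad\text{for infinitely many }N .
\]
There are at most $d^N$ intervals of generation $N$. So the images of the points of the second kind form a set of dimension at most $1/(1+\gamma)$. Thus (2) holds with $\varepsilon=\min\{\eta/3,\gamma/(1+\gamma)\}$.
\end{proof}

\subsection{Julia sets}

We pass from the plane to the circle by means of prime ends; see \cite[Chapter 2]{pom}.

\begin{lem}\label{l:prime}
Let $h:U\to U'$ be a partial homeomorphism from $K$ to $K'$. The set $\Omega$ of angles whose impressions lie in $U$ is open. There is a continuous injection $H:\Omega\to\uc$ such that the ray of $K$ at angle $\ta\in\Omega$ lands at $z$ if and only if the ray of $K'$ at angle $H(\ta)$ lands at $h(z)$.
\end{lem}

\begin{proof}
For $\ta\in\Omega$, some crosscut of a chain defining the prime end $\ta$ cuts off a domain $\Delta$ with compact closure in $U$. The prime ends in $\Delta$ form a neighborhood of $\ta$ contained in $\Omega$. The image $h(\Delta)$ is cut off from the complement of $K'$ by the image crosscut. As $h$ is a homeomorphism on $\ol\Delta$, it matches the null chains of crosscuts in $\Delta$ with those in $h(\Delta)$. This defines a continuous injection $H$, and $h$ carries principal sets to principal sets. The principal set is the accumulation set of the corresponding ray.
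\end{proof}

We use the theorem of Smirnov \cite{smi} and Zdunik \cite{zdu}: if $J_P$ is connected and is not a segment, then the angles whose rays share a landing point with another ray form a set of measure zero.

\begin{lem}\label{l:nonel}
If $J_P$ is connected and locally connected, and is neither a Jordan curve nor a segment, then $\sim_P$ is non-elementary.
\end{lem}

\begin{proof}
Since $J_P$ is not a Jordan curve, there is a pair. Taking preimages of its class shows that points belonging to pairs are dense. Suppose that an open arc $I$ contains no pair. Then a dense set of points of $I$ have partners outside $I$. Since $\sim_P$ is closed, all points of $I$ do. This contradicts the theorem just quoted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:julia}]
Let $\Psi_P$ be the inverse B\"ottcher map, extended continuously to $\{|w|\ge1\}$, and let $\psi_P:\uc\to J_P$ be the landing map. Harmonic measure is the image of Lebesgue measure under $\psi_P$.

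Suppose that the laminations are not commensurable, and let $h$ be a partial homeomorphism. The map $H$ of Lemma~\ref{l:prime} is defined on $\Omega=\psi_P^{-1}(U)$ and satisfies $\psi_Q\circ H=h\circ\psi_P$. So it is an isomorphism on each arc of $\Omega$. By the Main theorem there is a $\sigma$-compact set $E$ of full measure in $\Omega$ such that $H(E)$ is null. The image of harmonic measure under $h$ is carried by $\psi_Q(H(E))$. By the theorem of Smirnov and Zdunik, the $\psi_Q$-preimage of this set differs from $H(E)$ by a null set. Hence $h$ is singular.

Suppose now that the laminations are commensurable. Let $A$ be an affine isomorphism, with slope $\lambda$, and let $G$ be a hole as in Lemma~\ref{l:hole}. The rays at the endpoints of $G$, with their landing point, bound an open sector $S$ containing the rays with angles in $G$. Define $S'$ from $A(G)$ in the same way. The formula
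\[
\varphi\big(\Psi_P(\exp(u+2\pi it))\big)=\Psi_Q\big(\exp(|\lambda|u+2\pi iA(t))\big),\qquad u\ge0,\ t\in\ol G,
\]
defines a homeomorphism between the sets obtained from $\ol S$ and $\ol{S'}$ by removing the bounded Fatou components. These components are the insides of the Jordan curves in $\psi_P(\ol G)$ and in $\psi_Q(A(\ol G))$, and their diameters tend to zero. By the Schoenflies theorem, $\varphi$ extends to a partial homeomorphism $S\to S'$. It multiplies harmonic measure by $|\lambda|$, so it is not singular.

Finally, assume the additional hypotheses. Then $\varphi$ is holomorphic or antiholomorphic on $S\sm J_P$. Replacing $Q$ by $\ol Q$ if necessary, we may assume that it is holomorphic. The basin of infinity of $P$ is a H\"older domain \cite{prs}. Hence $J_P$ has zero area, and every continuous function on the plane which is in $W^{1,2}$ off $J_P$ is in $W^{1,2}$ \cite{js}. Since $\varphi$ is injective, $|\varphi'|^2$ is integrable over $C\sm J_P$ for every compact $C\subset S$. Multiplying $\varphi$ by smooth cutoff functions, we get $\varphi\in W^{1,2}_{\mathrm{loc}}(S)$. By Weyl's lemma $\varphi$ is holomorphic on $S$, and Theorem~\ref{t:dfg} applies.
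\end{proof}

\subsection{The Mandelbrot set}

The parameter rays are not organized by a single invariant lamination. We will see, however, that near a typical angle $\ta$ they follow the lamination of the polynomial at which the parameter ray $\ta$ lands.

Write $\si=\si_2$ and $D_\ta=\si^{-1}(\ta)$. Two angles have \emph{the same $\ta$-itinerary} if their orbits miss $D_\ta$ and, for every $j\ge0$, their $\si^j$-images lie in the same component of $\uc\sm D_\ta$. Two angles \emph{co-land} if their parameter rays land at the same point. We need the following known facts.

\begin{thm}\label{t:known}
There is a Borel set $\Theta$ of irrational angles, of full measure, such that for each $\ta\in\Theta$:
\begin{enumerate}
\item the impression of the parameter ray at angle $\ta$ is a point $c(\ta)$, at which no other parameter ray lands;
\item the Julia set of $z^2+c(\ta)$ is a dendrite, $\ta$ is the only external angle of its critical value, and every arc in it contains a point with rational external angles;
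\item two rational angles are equivalent under the lamination $\sim_\ta$ of this polynomial if and only if they have the same $\ta$-itinerary.
\end{enumerate}
Moreover, a strictly preperiodic angle $\alpha$ co-lands with a rational angle $\beta$ if and only if they have the same $\alpha$-itinerary.
\end{thm}

The description of harmonically typical parameters, which are non-renormalizable with all cycles repelling, is in \cite{zak}. The claims about impressions and arcs follow from Yoccoz's theorems on the shrinking of puzzle pieces \cite{hub}. The statements about itineraries are standard; see \cite{dh,sch,kiwi2}. By Lemma~\ref{l:nonel}, $\sim_\ta$ is non-elementary.

For $m\ge2$, call an integer $N>m$ \emph{$m$-free} for $\ta$ if
\[
\dist(\si^j(\ta),\ta)>2^{j+1-N}\quad\text{for all }1\le j\le N-m .
\]
The map $\ta\mapsto(2^j-1)\ta$ preserves Lebesgue measure. Hence, for each $N$, the angles for which $N$ is not $m$-free form a set of measure at most $2^{3-m}$.

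\begin{lem}\label{l:sim}
Let $\ta\in\Theta$, let $N_k\to\infty$ be $m$-free for $\ta$, put $n_k=N_k-m$, and suppose that $\si^{n_k}(\ta)\to z$. Let $W$ be the open arc of radius $2^{-m-1}$ about $z$. For large $k$, let $\tau_k$ be the branch of $\si^{-n_k}$ on $W$ taking $\si^{n_k}(\ta)$ to $\ta$.
\begin{enumerate}
\item Let $a,b\in W$ be rational. For large $k$, the angles $\tau_k(a)$ and $\tau_k(b)$ co-land if and only if $a\sim_\ta b$.
\item Let $G\subset W$ be a hole of a $\sim_\ta$-class, and let $a_k\to a\in G$ and $b_k\to b\in G$. If $\tau_k(a_k)$ and $\tau_k(b_k)$ co-land for all large $k$, then $a\sim_\ta b$.
\item The endpoints of any hole of a $\sim_\ta$-class form a limit of rational pairs lying in that hole.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The arc $\tau_k(W)$ lies in $I_k=[\ta-2^{-N_k},\ta+2^{-N_k}]$. Since $N_k$ is $m$-free, $\si^j(I_k)$ misses $I_k$ for $1\le j\le n_k$. Put $\alpha=\tau_k(a)$. It tends to the irrational angle $\ta$, so for large $k$ it is not in the finite orbit of $a$. Thus $\alpha$ is strictly preperiodic.

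For $0\le j<n_k$, the arc $\si^j(I_k)$ misses $D_\alpha$, because its image misses $\alpha$. So the first $n_k$ positions of $\tau_k(a)$ and $\tau_k(b)$ relative to $D_\alpha$ agree. From then on they follow the finite orbits of $a$ and $b$. For large $k$, these orbits are divided by $D_\alpha$ in the same way as by $D_\ta$. Now apply Theorem~\ref{t:known}.

(2) Let $\psi$ be the landing map of the dendrite. Suppose that $\psi(a)\ne\psi(b)$. Choose two distinct points with rational angles in the open arc of the dendrite between $\psi(a)$ and $\psi(b)$. The class of each of them separates $a$ from $b$. It therefore meets $G$, lies in $G$, and contains a rational pair which crosses the chord $ab$. For large $k$, the $\tau_k$-image of this pair co-lands by (1), and crosses the chord joining $\tau_k(a_k)$ to $\tau_k(b_k)$. Two crossing pairs of co-landing rays have the same landing point. So the $\tau_k$-images of all four rational angles co-land. By (1) the two chosen points coincide, a contradiction.

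(3) Let $(a,b)$ be a hole and $w\in(a,b)$. Choose points $x_k\to\psi(a)$ with rational angles in the open arc of the dendrite between $\psi(a)$ and $\psi(w)$. The class of $x_k$ separates $w$ from $a$ and from $b$, so it has an angle in $(a,w)$ and an angle in $(w,b)$. Every limit of these angles belongs to the class of $a$. Hence they converge to $a$ and to $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mand}]
Let $H:\Omega\to\uc$ be given by Lemma~\ref{l:prime}. The set $\Omega$ contains every $\ta\in\Theta$ with $c(\ta)\in U$. Both $H$ and $H^{-1}$ preserve co-landing. Since $H$ is locally monotone, it has a finite derivative almost everywhere.

For $\lambda>0$, let $E_\lambda$ be the set where this derivative exists and $|H'|\ge\lambda$. For a Borel set $Y$, the measure of $E_\lambda\cap H^{-1}(Y)$ is at most $1/\lambda$ times the measure of $Y$. Hence $\ta$ and $H(\ta)$ both belong to $\Theta$ for almost every $\ta\in E_\lambda$. Also, for each $N$, the angles $\ta\in E_\lambda$ such that $N$ fails to be $m$-free for $\ta$ or for $H(\ta)$ have measure at most $2^{3-m}(1+1/\lambda)$. By Fatou's lemma the same bound holds for the angles where this failure occurs for all large $N$. Let $m\to\infty$ and then $\lambda\to0$. We see that for almost every $\ta$ with $H'(\ta)\ne0$, both $\ta$ and $\vartheta=H(\ta)$ lie in $\Theta$, and there are $m$ and $N_k\to\infty$ which are $m$-free for both.

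Fix such a $\ta$. After passing to a subsequence, Lemma~\ref{l:sim} applies to $\ta$, with data $z,W,\tau_k$, and to $\vartheta$, with data $z',W',\tau_k'$. By differentiability at $\ta$, the maps $A_k=\si^{n_k}\circ H\circ\tau_k$ converge uniformly on $W$ to
\[
A(x)=z'+H'(\ta)(x-z).
\]
On a small arc $W_0$ about $z$ with $A(\ol{W_0})\subset W'$, we have $H\circ\tau_k=\tau'_k\circ A_k$ for large $k$. Choose a hole $G$ of a $\sim_\ta$-class with closure in $W_0$. Then choose a hole $G'$ of a $\sim_\vartheta$-class with closure in $A(G)$.

We claim that $A:A^{-1}(G')\to G'$ is an isomorphism. Let $a,b$ be a rational $\sim_\ta$-pair in $A^{-1}(G')$. By Lemma~\ref{l:sim}(1), $\tau_k(a)$ and $\tau_k(b)$ co-land for large $k$. So do their $H$-images $\tau'_k(A_k(a))$ and $\tau'_k(A_k(b))$. By Lemma~\ref{l:sim}(2), $A(a)\sim_\vartheta A(b)$. By Lemma~\ref{l:sim}(3) and closedness, the same holds for the endpoints of each hole with closure in $A^{-1}(G')$. By transitivity it holds for all pairs in this arc. The same argument applies to $A^{-1}$, with Lemma~\ref{l:sim}(2) used in $G$. This proves the claim.

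By Theorems~\ref{t:affine} and~\ref{t:quad}, $\sim_\vartheta$ equals $\sim_\ta$ or its reflection. The only $\sim_\ta$-class on which $\si$ is not injective is $D_\ta$, and similarly for $\vartheta$. Hence $\vartheta=\pm\ta$, and $h(c(\ta))$ is $c(\ta)$ or its complex conjugate.

Let $Z=\{c\in U:h(c)\ne c,\ h(c)\ne\ol c\}$. We have shown that $\omega_\M|_Z$ is carried by the points $c(\ta)$ with $\ta\in E=\{\ta\in\Theta\cap\Omega:H'(\ta)=0\}$. The set $H(E)$ is null. If the parameter ray at an angle of $\Theta$ lands in $h(c(E))$, then that angle lies in $H(E)$, by Theorem~\ref{t:known}(1). Therefore $h(c(E))$ has harmonic measure zero, and $h$ is singular on $Z$.

If $h_*(\omega_\M|_U)$ is absolutely continuous, it follows that $\omega_\M(Z)=0$. The set $Z$ is open and the support of $\omega_\M$ is $\partial\M$, so $Z\cap\partial\M=\emptyset$.
\end{proof}

\end{document}
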